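\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{remi}{Remark}
\newtheorem*{defni}{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}\newcommand{\cE}{\mathcal E}\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cD}{\mathcal D}
\newcommand{\fQ}{\mathfrak Q}\newcommand{\ft}{\mathfrak t}\newcommand{\fg}{\mathfrak g}
\newcommand{\sS}{\mathscr S}\newcommand{\kb}{\bar k}
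\newcommand{\BT}{\mathrm{BT}}\newcommand{\KS}{\mathrm{KS}}\newcommand{\nc}{\mathrm{nc}}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\tr}{tr}
\newcommand{\heading}[1]{\medskip\noindent\textbf{#1.}}

\title{A converse to Serre--Tate theory for Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Integral canonical models of Shimura varieties of abelian type are formally \'etale over the stack $\BT^{\cG,\mu}_\infty$. We prove a converse: every smooth projective variety over a finite field of odd characteristic which is formally \'etale over $\BT^{\cG,\mu}_\infty$ is, up to a finite \'etale cover, a torsor under an abelian scheme over the reduction of a Hermitian locally symmetric variety. Nothing is assumed about the reductive group, the monodromy or the Newton polygons. We also show that a formally smooth map with reductive monodromy and rational Frobenius polynomials factors through such a reduction, again after a finite \'etale cover. In higher rank this identifies the family with the one carried by a Shimura variety, and proves that it is of geometric origin in types $A$, $B$ and $C$.
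\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The reduction modulo $p$ of a Shimura variety is defined indirectly. One forms an arithmetic quotient of a bounded symmetric domain, descends it to a number field, and then selects an integral model. If Shimura varieties are moduli spaces of motives, it should be possible to recognize their reductions within characteristic $p$, from the motivic data which they carry. This problem was posed by Xia \cite{Xia2}, who studied it for curves.

Serre--Tate theory suggests what the criterion should be. Let $\cG$ be a reductive group over $\Z_p$ and $\mu$ a minuscule cocharacter. Following Drinfeld, Gardner--Madapusi \cite{GM} construct a formal stack $\BT^{\cG,\mu}_\infty$ of prismatic $F$-gauges with $\cG$-structure of type $\mu$, called \emph{apertures}. For $\cG=\mathrm{GL}_h$ these are $p$-divisible groups. Imai--Kato--Youcis \cite{IKY} prove that integral canonical models of abelian type are formally \'etale over this stack, and use this to single them out among the models of a \emph{given} Shimura variety. Madapusi--Youcis \cite{MY} extend this to further Shimura data, including exceptional ones at large primes.

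We ask which varieties in characteristic $p$ have this Serre--Tate property when no Shimura variety is given. Write $\cD(\cG,\mu)$ for the bounded symmetric domain whose compact dual is the flag variety of $\mu$.

\begin{thmi}[see Theorem \ref{thm:structure} and \S\ref{ss:lift}]\label{i:etale}
Let $X$ be a smooth projective variety over a finite field of odd characteristic, with a formally \'etale map to the special fiber of $\BT^{\cG,\mu}_\infty$. After passing to a finite \'etale cover, $X$ is a torsor under an abelian scheme over a smooth projective variety $S$ such that:
\begin{enumerate}
\item $S$ has ample canonical bundle and is formally \'etale over the special fiber of $\BT^{\cM,\nu}_\infty$, for a Levi subgroup $\cM$ of $\cG$ and a conjugate $\nu$ of $\mu$;
\item $S$ has a canonical smooth projective lift $\sS$ to the Witt vectors, and $\sS(\C)=\Gamma\backslash\cD(\cM,\nu)$ for a cocompact lattice $\Gamma$.
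\end{enumerate}
\end{thmi}

The abelian scheme cannot be omitted. A point of an ordinary abelian variety $A$ defines an extension of $\Q_p/\Z_p$ by the connected part of $A[p^\infty]$, and this makes $A$ formally \'etale over the stack of $p$-divisible groups of height $\dim A+1$. The same construction makes the universal abelian surface over a quaternionic Shimura curve formally \'etale over the stack of $p$-divisible groups of height $4$ and dimension $1$.

\begin{remi}
For $p$-divisible groups of height $2$ on curves, the canonical lift is due to Xia \cite{Xia1}; see \cite{Moc}, \cite{LSYZ} and \cite{Kri} for closely related results. Over $\C$, the analogous problem concerns holomorphic geometric structures modeled on compact Hermitian symmetric spaces; see Kobayashi--Ochiai \cite{KO}, Jahnke--Radloff \cite{JR} and McKay \cite{McK}. Those results do not apply to $X$, because we do not know that its formal lift is algebraizable. We construct the fibration in characteristic $p$ and lift only its base. When $S$ is a point, the conclusion resembles the theorem of Mehta--Srinivas \cite{MS} on ordinary varieties with trivial tangent bundle.
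\end{remi}

\heading{The moduli property}
A moduli space should also receive a map from every family of the objects which it classifies. We prove this for versal families satisfying two conditions expected of pure motives with rational coefficients.

\begin{defni}
An aperture on a smooth variety over a finite field is \emph{semisimple} if the monodromy group of its underlying isocrystal is reductive. It is \emph{rational} if, in some faithful representation of $\cG_{\Q_p}$, the characteristic polynomial of Frobenius at every closed point has coefficients in $\Q$.
\end{defni}

\begin{thmi}[see Theorem \ref{thm:structure} and \S\ref{ss:lift}]\label{i:smooth}
Let $X$ be a smooth projective variety over a finite field of odd characteristic, and $\fQ$ a semisimple rational aperture on $X$ whose classifying map is formally smooth. After passing to a finite \'etale cover, $\fQ$ is pulled back along a smooth surjection $X\to S$, where $S$ satisfies \emph{(1)} and \emph{(2)} of Theorem \ref{i:etale} with $(\cM,\nu)=(\cG,\mu)$.
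\end{thmi}

Here $X$ need not lift to characteristic $0$, even formally. Rationality cannot be dropped. Indeed, take a compact quaternionic Shimura surface at a split prime and retain one of the two factors of its aperture. The result is formally smooth, but no finite \'etale cover of the surface fibers over a hyperbolic curve, as all these covers have $b_1=0$.

\heading{Shimura varieties and geometric origin}
Say that $\sS$ has \emph{higher rank} if no finite \'etale cover of $\sS_\C$ has a ball quotient of positive dimension as a direct factor. This is automatic if no factor of the flag variety is a projective space. Let $G^\nc$ be the product of the $\Q_p$-simple factors of $\cG^{\mathrm{ad}}_{\Q_p}$ in which $\mu$ is non-trivial.

\begin{thmi}[see Theorem \ref{thm:shimura} and Corollary \ref{cor:origin}]\label{i:shimura}
In Theorem \ref{i:smooth}, suppose that $\sS$ has higher rank.
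\begin{enumerate}
\item The generic fiber of $\sS$ shares a finite \'etale cover with a component of a Shimura variety. On this cover the $G^\nc(\Q_p)$-local system attached to the aperture is a direct factor of the canonical local system of the Shimura variety.
\item If all factors of $G^\nc$ have type $A$, $B$ or $C$, then there are a smooth variety $U$, a dominant generically finite map $U\to X$, and an abelian scheme $A/U$ such that the $F$-isocrystal attached to $\fQ$ and $\Lie G^\nc$ is, on $U$, a direct summand of $\End H^1_{\mathrm{crys}}(A/U)$.
\end{enumerate}
The same statements hold for the $\cM$-aperture in Theorem \ref{i:etale}.
\end{thmi}

\begin{remi}
Irreducible coefficient objects with finite determinant on a smooth variety over a finite field are expected to be of geometric origin (see \cite[1.2.10]{Del80} and \cite{Dri}). On curves this follows from the Langlands correspondence. Part (2) gives a class of cases in higher dimension.
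\end{remi}

\begin{remi}
The rank hypothesis excludes, among others, Mochizuki's ordinary curves \cite{Moc}, most of which are not arithmetic. We do not claim that $\Gamma$ is a congruence subgroup, we do not determine which abelian schemes occur in Theorem \ref{i:etale}, and we do not treat non-proper varieties.
\end{remi}

\heading{Outline of the proof}
In \S\ref{s:levi} we show that versality forces a parabolic reduction of the $F$-isocrystal to be integral, which reduces us to semisimple apertures. In \S\ref{s:leaves} we study \emph{leaves}, the complete subvarieties of maximal dimension inside an Ekedahl--Oort stratum. The theory of companions shows that the monodromy along a leaf is finite. Deformation theory then makes each leaf move, and $S$ is obtained as a component of the Hilbert scheme of $X$. In \S\ref{s:shimura} we lift $S$ and apply the theorems of Simpson and Margulis.

\heading{Notation and conventions}
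\begin{itemize}[label=$\diamond$,leftmargin=.2in]
\item The prime $p$ is odd, $k$ is a finite field of characteristic $p$, $W=W(k)$ and $K=W[1/p]$. We enlarge $k$ freely, and fix an isomorphism $\overline K\simeq\C$.
\item Varieties, and their finite \'etale covers, are geometrically connected.
\item Frobenius lifts are denoted by $\sigma$. All isocrystals are convergent.
\item We normalize the sign and Frobenius twist of $\mu$ so that it splits the Hodge filtration. Write $L$ for its centralizer, $U^\pm$ for the unipotent subgroups of weight $\pm1$, $P^\pm=LU^\pm$ and $d=\dim U^-$.
\item An aperture is \emph{formally smooth} (resp.\ \emph{formally \'etale}) if its classifying map is so, after base change of the stack to the ground ring.
\item A vector bundle on a projective variety is \emph{numerically flat} if it and its dual are nef. Such bundles are semistable of degree $0$ and are preserved by extensions, pullbacks and tensor operations. A non-zero section of one vanishes nowhere (see \cite{Lan}).
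\end{itemize}

\section{Preliminaries on apertures and $F$-isocrystals}\label{s:prelim}

In this section we collect the results on which the proofs rely.

\subsection{Deformation theory}

\begin{nota}
Let $\fQ$ be an aperture on a smooth $k$-variety $X$, and $\xi$ a representation of $\cG$ on a finite free $\Z_p$-module. We write:
\begin{itemize}[label=$\diamond$,leftmargin=.3in]
\item $E(\xi)$ for the associated locally free crystal, and $\cE(\xi)=(E(\xi)[1/p],\varphi)$ for the $F$-isocrystal,
\item $\bar E(\xi)=E(\xi)/p$ for the de Rham bundle, with its connection and Hodge filtration,
\item $\ft=\gr^{-1}\bar E(\Lie\cG)$, a vector bundle of rank $d$, and $\omega=(\det\ft)^{-1}$,
\item $\KS\colon T_X\to\ft$ for the Kodaira--Spencer map.
\end{itemize}
\end{nota}

We use the following facts from \cite{GM} and \cite[Theorem 3.27, Propositions 3.31 and 3.32]{IKY}.
\begin{enumerate}[(D1)]
\item The lifts of an aperture along a square-zero thickening of affine schemes with ideal $J$ have no automorphisms. They correspond to lifts of the Hodge filtration, and so form a torsor under $\ft\otimes J$. In particular, $\fQ$ is formally smooth (resp.\ formally \'etale) exactly when $\KS$ is surjective (resp.\ bijective).
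\item An aperture over $\kb$ has a universal deformation in characteristic $p$. Its base is $\Spf\kb[[t_1,\dots,t_d]]$ and its Kodaira--Spencer map is bijective.
\item $\BT^{\cG,\mu}_\infty$ is the limit of the smooth formal Artin stacks $\BT^{\cG,\mu}_n$, which have affine diagonal.
\end{enumerate}

\begin{lem}\label{lem:crystals}
Crystalline realization is fully faithful on apertures over any quasi-syntomic $k$-scheme. For $X$ smooth, its essential image consists of the $F$-crystals with $\cG$-structure which, \'etale locally on $X$ and on a smooth formal lift $\Spf A$ with a Frobenius lift, have a trivialization in which
\begin{equation}\label{eq:form}
\varphi=g\cdot\sigma(\mu)(p),\qquad g\in\cG(A).
\end{equation}
\end{lem}
\begin{proof}
On quasi-syntomic $k$-schemes, prismatic and crystalline $F$-crystals agree \cite[Example 4.7]{BS}. By \cite[Proposition 1.48]{IKY}, the functor from apertures to $F$-crystals of type $\mu$ is fully faithful on such schemes and is an equivalence over perfect rings. Both sides satisfy quasi-syntomic descent, and the perfection of $X$ covers $X$. Hence it is an equivalence over $X$.

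Being of type $\mu$ is a flat-local condition, and is implied by \eqref{eq:form}. Conversely, choose a trivialization in which $\mu$ splits the Hodge filtration. Then $\varphi\,\sigma(\mu)(p)^{-1}$ is integral over the perfection of $A$, which is faithfully flat over $A$, and so is integral over $A$.
\end{proof}

In a trivialization as in \eqref{eq:form}, $\mu$ splits the Hodge filtration, and $\KS$ is the reduction modulo $p$ of the weight $-1$ component of the connection form.

\subsection{Ekedahl--Oort strata}\label{ss:EO}
An aperture on $X$ gives a map from $X$ to the stack of $\cG$-zips of type $\mu$, and the bundles $\gr^i\bar E(\xi)$ are pulled back along it. This map is smooth if $\fQ$ is formally smooth, by \cite[Theorems D and E]{GM} (cf.\ \cite[\S3.5]{IKY}). The stack of zips has finitely many geometric points. Each has codimension at most $d$, and the reduced identity component of its automorphism group is unipotent (see \cite{PWZ1} and \cite{PWZ2}). The preimages of these points in $X_{\kb}$ are the \emph{strata}.

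\begin{lem}[Goldring--Koskivirta]\label{lem:hasse}
Let $Z\subseteq X_{\kb}$ be an integral closed subscheme. Some positive power of $\omega$ has a section over $Z$ whose non-vanishing locus is the intersection of $Z$ with the stratum of its generic point.
\end{lem}
\begin{proof}
On each geometrically simple factor where $\mu$ is non-trivial, the sum of the roots of $U^+$ is the dual Coxeter number times a cominuscule fundamental weight. So the character of $L$ defining $\omega$ is quasi-constant \cite[\S1.2]{GK1}, and in particular orbitally $p$-close. It is also $L$-ample. By \cite[Theorem 3.2.3]{GK2}, a positive power of $\omega$ has, on the closure of each zip stratum, a section which vanishes exactly on the boundary. Pull this section back to $Z$.
\end{proof}

\subsection{Weights and companions}
The following statements concern smooth projective varieties over $k$ and $F$-isocrystals with $\overline\Q_p$-coefficients.
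\begin{enumerate}[(C1)]
\item If the isocrystal underlying an $F$-isocrystal is semisimple, then so is its pullback to any smooth variety \cite[\S3]{DA1}.
\item Every irreducible $F$-isocrystal is a constant twist of one with determinant of finite order. The latter is pure of weight $0$, its Frobenius polynomials have coefficients in a number field, and their roots are units away from $p$. It has an $\ell$-adic companion for every embedding of this field into $\overline\Q_\ell$, including for $\ell=p$, and these companions are irreducible. Semisimple objects are determined by their Frobenius polynomials. See \cite{Abe}, \cite{AE} and \cite{KedC}.
\item Pure companions have spaces of geometric invariants of the same dimension. Indeed, by the theory of weights \cite{Del80,KedN}, the factor of the $L$-function coming from $H^0$ is determined by the $L$-function.
\end{enumerate}
For the semicontinuity and purity of Newton polygons, slope filtrations, and the equivalence between unit-root $F$-isocrystals and representations of the fundamental group, we refer to \cite{Katz} and \cite{KedN}.

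\section{Reduction to a Levi subgroup}\label{s:levi}

In this section we show that the semisimplification of a formally smooth aperture is again a formally smooth aperture. The issue is integrality: in general, a subobject of an $F$-isocrystal does not cut out a direct summand of a given lattice.

\begin{prop}\label{prop:levi}
Let $\fQ$ be a formally smooth aperture on a smooth $k$-variety $X$. There are a parabolic subgroup $\cP\subseteq\cG$, with unipotent radical $\cU$ and Levi quotient $\cM$, and a conjugate $\nu$ of $\mu$ with values in $\cP_W$, with the following properties.
\begin{enumerate}
\item The $F$-crystal of $\fQ$ has a reduction to $\cP$ in which, \'etale locally, $\varphi\in\cP(A)\,\sigma(\nu)(p)$.
\item The induced $\cM$-aperture $\fQ_\cM$ is semisimple. It is rational if $\fQ$ is.
\item There is an exact sequence
\begin{equation}\label{eq:tangent}
0\to\gr^{-1}\bar E(\Lie\cU)\to\ft\to\ft_\cM\to0
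\end{equation}
compatible with the Kodaira--Spencer maps. In particular, $\fQ_\cM$ is formally smooth.
\end{enumerate}
If $\fQ$ is semisimple, then $\cP=\cG$.
\end{prop}

\begin{proof}
\emph{Step 1: the rational reduction.}
Trivialize the crystal at a point of $X(k)$. Let $\Lambda\subseteq\cG_K$ be the monodromy group of the isocrystal and $b$ the Frobenius at this point, so that $b\sigma(\Lambda)b^{-1}=\Lambda$. Borel--Tits \cite{BT} attach to the unipotent radical $R_u(\Lambda)$ a canonical parabolic subgroup. It contains the normalizer of $R_u(\Lambda)$, and its unipotent radical contains $R_u(\Lambda)$. Being canonical, it is stable under $b\sigma$. Its conjugacy class is therefore defined over $\Q_p$ and, as $\cG$ is quasi-split, contains the generic fiber of a parabolic $\cP\subseteq\cG$.

Let $V$ be the saturated subrepresentation of $\bigwedge^{\dim\cU}\Lie\cG$ generated by the line $\det\Lie\cU$. Then $V[1/p]$ is a highest weight representation, and we have a finite morphism $\cG/\cP\to\mathbb P(V)$ which is a closed immersion over $\Q_p$. The Borel--Tits parabolic defines a sub-$F$-isocrystal $\cL\subseteq\cE(V)$ of rank one which, in local trivializations, is a point of $(\cG/\cP)(A[1/p])$.

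Let $w$ be the least weight of $\mu$ on $V$. Let $Z\subseteq(\cG/\cP)_W$ be the $L$-orbit formed by the parabolics containing a Borel subgroup of $P^-$. The corresponding lines have weight $w$. The action map $U^+\times Z\to\cG/\cP$ is smooth, with image the open $P^+$-orbit $\Omega$. By the Bruhat decomposition, $\Omega$ is the locus of lines with non-zero component in weight $w$.

\smallskip
\emph{Step 2: the generic point.}
Work in a chart \eqref{eq:form} with $A/p$ a domain, and let $\cO$ be the completion of $A_{(p)}$. We claim that $\varphi$ sends a primitive generator of $\cL$ over $\cO$ to $p^w$ times a primitive vector.

By properness, $\mu(p)\cL$ is a point $y$ of $(\cG/\cP)(\cO)$. Decompose the connection form by weights as $a_{-1}+a_0+a_1$. The parabolic subalgebra attached to $y$ is horizontal for the connection with form $p^{-1}a_{-1}+a_0+pa_1$. Multiply by $p$ and reduce modulo $p$. Since $\KS$ is surjective, we find that $\Lie U^-$ normalizes the Lie algebra of the parabolic $\bar y$. As $p$ is odd, every root has non-zero differential, so parabolic subalgebras are self-normalizing. Thus $\Lie U^-\subseteq\Lie\bar y$.

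Over the algebraic closure of the residue field, $\bar y$ and $P^-$ share a maximal torus, and comparing roots gives $U^-\subseteq\bar y$. The intersection $\bar y\cap P^-$ maps onto a parabolic subgroup of $P^-/U^-$. Hence $\bar y$ contains a Borel subgroup of $P^-$, and so lies in $Z$.

By smoothness we can write $y=uz$, with $z\in Z(\cO)$ and $u\in U^+(\cO)$ congruent to $1$ modulo $p$. Then $u'=\mu(p)^{-1}u\mu(p)$ also lies in $U^+(\cO)$. If $v$ is a primitive generator of $z$, then $u'v$ is a primitive generator of $\cL$, and
\[
\varphi(\sigma^*(u'v))=g\,\sigma(\mu(p)u'v)=p^w\,g\,\sigma(uv).
\]
This proves the claim.

\smallskip
\emph{Step 3: integrality.}
The module $\ell=\cL\cap(V\otimes A)$ is reflexive of rank one over a regular ring. Shrinking, we may assume that it has a generator $v$. Then $\varphi(\sigma^*v)=cv$ with $c\in A[1/p]^\times$, and $c\in p^wA^\times$ by Step 2. Therefore
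\begin{equation}\label{eq:unit}
g\,\sigma\big(p^{-w}\mu(p)v\big)\in A^\times v.
\end{equation}
We now use an argument modeled on \cite[Theorem 2.1]{Fal}. Let $I\subseteq A/p$ be the non-zero ideal generated by the coordinates of $v$. Since $p^{-w}\mu(p)$ is integral on $V$, equation \eqref{eq:unit} gives $I\subseteq I^p$. By Krull's intersection theorem $I$ is the unit ideal. So $\ell$ is an $A$-point of $\mathbb P(V)$, and hence of $\cG/\cP$ by finiteness and normality. These points are horizontal and glue to a reduction of the crystal to $\cP$.

\smallskip
\emph{Step 4: the type.}
Reducing \eqref{eq:unit} modulo $p$ shows that the weight $w$ component of $v$ vanishes nowhere, so $\ell\in\Omega(A)$. Changing the trivialization by an element of $P^+(A)$ preserves the shape \eqref{eq:form}. So, \'etale locally, we may arrange that $\ell$ is a fixed point $n\cP$ of $Z(W)$, with $n\in\cG(W)$.

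Change the trivialization by $n$ and put $\nu=n^{-1}\mu n$. Then $\nu$ factors through $\cP_W$, and $\varphi=g'\sigma(\nu)(p)$ with $g'\in\cG(A)\cap\cP(A[1/p])=\cP(A)$. This proves (1), and Lemma \ref{lem:crystals} produces $\fQ_\cM$.

The weight $-1$ space of $\nu$ in $\Lie\cG$ is contained in $\Lie\cP$, which gives (3). The monodromy group of $\fQ_\cM$ is a quotient of $\Lambda/R_u(\Lambda)$, so it is reductive. Finally, for a representation $\xi$ of $\cG$, the $F$-isocrystal of $\fQ_\cM$ in the restriction of $\xi$ to a Levi subgroup is the graded object of a filtration of $\cE(\xi)$. It has the same Frobenius polynomials, which proves (2).
\end{proof}

\section{Leaves and the fibration theorem}\label{s:leaves}

In this section we construct the map $X\to S$. Until \S\ref{ss:structure}, we fix a smooth projective $k$-variety $X$ with a formally smooth semisimple aperture $\fQ$, and put $e=\dim X-d$.

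\subsection{Apertures along a stratum}

We say that a crystal is \emph{trivial} on a pro-finite-\'etale cover if each of its reductions modulo $p^n$ is trivial at some finite level.

\begin{lem}\label{lem:lattice}
Let $Z$ be a smooth projective $\kb$-variety and $\widetilde Z\to Z$ a connected pro-finite-\'etale cover. Let $E$ and $E'$ be isogenous locally free crystals on $Z$. If $E'$ is trivial on $\widetilde Z$ and $E/p$ is numerically flat, then $E$ is trivial on $\widetilde Z$.
\end{lem}
\begin{proof}
Put $H(E)=\varprojlim_n\varinjlim_{Z'}H^0_{\mathrm{crys}}(Z'/W_n(\kb),E)$, where $Z'$ runs over the finite levels. This is a torsion-free $W(\kb)$-module, and $H(E)/p$ embeds in $\varinjlim H^0(Z',E/p)$. The module $H(E')$ is free of rank $\rk E$, so by the isogeny the same is true of $H(E)$. Linearly independent sections of a numerically flat bundle are independent in every fiber. So a basis of $H(E)$ trivializes $E$, by Nakayama's lemma.
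\end{proof}

\begin{prop}\label{prop:stratum}
Let $Z$ be a smooth projective $\kb$-variety with a map to $X_{\kb}$ whose image lies in one stratum. Then, on $Z$:
\begin{enumerate}
\item the bundles $\gr^i\bar E(\xi)$, and hence $\bar E(\xi)$, are numerically flat;
\item each $\cE(\xi)$ has constant Newton polygon;
\item $\fQ$ becomes constant on a pro-finite-\'etale cover;
\item if the isocrystal underlying $\fQ$ is trivial, then $\fQ$ is constant.
\end{enumerate}
\end{prop}
\begin{proof}
(1) We may assume that $Z$ is a curve. The zip on $Z$ is a torsor under the automorphism group of a point of the zip stack. After a finite surjective cover of $Z$ this torsor reduces to the reduced identity component, which is unipotent. The bundles in question then become iterated extensions of trivial bundles.

(2) For $j,n\geq1$, write $\bigwedge^j\varphi^n=p^a\psi$, where $\psi$ is a morphism of crystals which is non-zero modulo $p$. By (1) its reduction vanishes nowhere. So the least Hodge slope of $\bigwedge^j\varphi^n$ equals $a$ at every point. Dividing by $n$ and passing to the limit, the least Newton slope of $\bigwedge^j\cE(\xi)$ is constant \cite[\S1.4]{Katz}. This holds for all $j$, which proves (2).

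(3) Descend $Z$ to a finite field, and choose $\xi$ so that $\cG$ is the stabilizer of a collection of tensors in $\xi$. By (2), $\cE(\xi)$ has a slope filtration, and by (C1) this filtration splits on underlying isocrystals. Each isoclinic piece is unit-root for a power of $\varphi$ divided by a power of $p$. It therefore has a lattice which is trivial on the universal pro-finite-\'etale cover $\widetilde Z$. By (1) and Lemma \ref{lem:lattice}, $E(\xi)$ is trivial on $\widetilde Z$. The tensors and $\varphi$ are horizontal, hence constant, and we conclude by Lemma \ref{lem:crystals}.

(4) Apply the last argument with $\widetilde Z=Z$.
\end{proof}

\begin{defn}
A \emph{leaf} is a non-empty connected reduced closed subscheme of $X_{\kb}$ which has pure dimension $e$ and is contained in one stratum.
\end{defn}

\begin{prop}\label{prop:leaves}
A closed subscheme of $X_{\kb}$ supported in one stratum has dimension at most $e$. Every leaf $Y$ is smooth, with $T_Y=\ker(\KS)|_Y$. Distinct leaves are disjoint, and there is at least one leaf.
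\end{prop}
\begin{proof}
Let $Y$ be a reduced closed subscheme contained in one stratum, and $x$ a closed point of $Y$. Let $c_x$ be the map from the completion $\widehat X_x$ to the deformation space of $\fQ_x$. It is formally smooth, as $\KS$ is surjective. So its closed fiber $F_x$ is formally smooth of dimension $e$, with tangent space $\ker(\KS_x)$.

We claim that $\widehat Y_x\subseteq F_x$. If a smooth projective curve maps to $Y$, then by Proposition \ref{prop:stratum}(3) the aperture is constant on each of its formal discs. So a disc centered over $x$ maps into $F_x$. Now suppose that some function $h$ in the ideal of $F_x$ is non-zero on $\widehat Y_x$. The latter is reduced by excellence, so $h$ is non-zero on some formal arc in $\widehat Y_x$. By Artin approximation, this arc agrees to arbitrarily high order with a formal disc of a smooth projective curve mapping to $Y$. Then $h$ is non-zero on such a disc, a contradiction.

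The claim gives $\dim Y\leq e$, and $\widehat Y_x=F_x$ if $Y$ is a leaf. The union of two leaves which meet is again a leaf, hence smooth, so the two coincide. Finally, a non-empty stratum of largest codimension is closed, and has pure dimension at least $e$ by \S\ref{ss:EO}. Its connected components are leaves.
\end{proof}

\subsection{Monodromy along a leaf}

The following criterion is essentially due to Koshikawa \cite{Kos}.

\begin{lem}\label{lem:finite}
Let $\cN$ be an irreducible $F$-isocrystal with $\overline\Q_p$-coefficients and determinant of finite order on a smooth projective $k$-variety. If all its $p$-adic companions have constant Newton polygon, then $\cN$ is trivial on a finite \'etale cover.
\end{lem}
\begin{proof}
Each companion is irreducible and has a slope filtration, so it is isoclinic. Its determinant has finite order, so it is unit-root. By (C2) and Kronecker's theorem, the Frobenius eigenvalues of $\cN$ are roots of unity of bounded degree. By Chebotarev density, the irreducible representation of the fundamental group attached to $\cN$ has only finitely many traces. By Burnside's theorem its image is finite.
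\end{proof}

For abelian varieties the next statement is due to Tsuzuki \cite{Tsu} and D'Addezio \cite{DA2}. We deduce it from the semistable lattices of Esnault--Shiho.

\begin{lem}\label{lem:flat}
On a smooth projective $\kb$-variety $Y$ with numerically flat tangent bundle, every $F$-isocrystal has constant Newton polygon.
\end{lem}
\begin{proof}
By purity of the Newton stratification, and by taking exterior powers, it suffices to show that the least Newton slope at the generic point of a prime divisor $\Delta$ equals the generic one. The socle filtration of the underlying isocrystal is stable under $\varphi$, so we may assume that this isocrystal is semisimple.

Fix a polarization. By the theorem of Langton type in \cite[\S4]{ES}, an irreducible isocrystal has a coherent lattice whose reduction modulo $p$ is torsion-free and slope semistable as a module with connection. The degree of this reduction does not depend on the lattice and is multiplied by $p$ under Frobenius pullback. Frobenius permutes the irreducible summands of our isocrystal, so each has degree $0$. Let $E$ be the direct sum of their lattices.

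Since $\mu_{\max}(\Omega^1_Y)\leq0$, semistable sheaves on $Y$ are strongly semistable \cite{MR}, and so their tensor products with $\Omega^1_Y$ are semistable of the same slope. Hence a connection preserves the Harder--Narasimhan filtration. It follows that $E/p$ and all its Frobenius pullbacks are semistable sheaves of degree $0$.

Write $\varphi^n=p^{a_n}\psi_n$, where $\psi_n\colon F^{n*}E\to E$ is non-zero modulo $p$. The crystal $E$ is locally free at the generic point of $\Delta$. If $\psi_n$ vanished modulo $p$ there, it would give a non-zero map $F^{n*}(E/p)\to(E/p)^{\vee\vee}(-\Delta)$, contradicting semistability. So the least Hodge slope of $\varphi^n$ is $a_n$ at the generic points of both $Y$ and $\Delta$, and the least Newton slope is $\lim a_n/n$ at both.
\end{proof}

\begin{prop}\label{prop:constant}
Suppose that either \emph{(a)} every leaf has numerically flat tangent bundle, or \emph{(b)} $\fQ$ is rational. Then, after replacing $X$ by a finite \'etale cover, $\fQ$ is constant on every leaf.
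\end{prop}
\begin{proof}
Both hypotheses pass to finite \'etale covers. Fix a faithful representation $\xi$, in case (b) one with rational Frobenius polynomials. Let $\cN_1,\dots,\cN_m$ be the constituents of $\cE(\xi)\otimes\overline\Q_p$, twisted to have determinants of finite order, and let $L_i$ be $\ell$-adic companions for some $\ell\neq p$. Replace $X$ by a finite \'etale cover on which the monodromy groups of the $L_i$ are torsion-free.

Let $Y$ be a leaf, descended to a finite field, and $\cN$ a constituent of $\cE(\xi)|_Y\otimes\overline\Q_p$. We claim that a constant twist of $\cN$ satisfies the hypothesis of Lemma \ref{lem:finite}. In case (a) this is Lemma \ref{lem:flat}. In case (b), the semisimplification of $\cE(\xi)|_Y$ is its own $p$-adic companion for every embedding. So the companions of $\cN$ are again constituents of $\cE(\xi)|_Y$. They have constant Newton polygon by Proposition \ref{prop:stratum}(2) and semicontinuity.

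By (C1) the isocrystal underlying $\cE(\xi)|_Y$ is semisimple, so the claim shows that it is trivial on a finite \'etale cover of $Y$. By (C3) on that cover, each $L_i|_Y$ has finite geometric monodromy. This monodromy is torsion-free, hence trivial. By (C3) on $Y$, each $\cN_i|_Y$ has trivial underlying isocrystal, and therefore so does $\cE(\xi)|_Y$. Now apply Proposition \ref{prop:stratum}(4).
\end{proof}

\subsection{The space of leaves}

\begin{thm}\label{thm:fibration}
Suppose that $\fQ$ is constant on every leaf. Then there is a smooth surjection $f\colon X\to S$ onto a smooth projective $k$-variety, whose geometric fibers over closed points are the leaves. The aperture $\fQ$ descends to a formally \'etale aperture on $S$, and the canonical bundle of $S$ is ample.
\end{thm}

\begin{proof}
If $e=0$ we take $S=X$, and only Step 4 is needed. Assume that $e>0$, and fix an ample class $H$ on $X$.

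\smallskip
\emph{Step 1: a leaf moves.}
Let $Y$ be a leaf, and $D=\Spf\kb[[t_1,\dots,t_d]]$ the deformation space of the constant value of $\fQ|_Y$. We construct a map $c$ from the formal completion $\widehat X_Y$ to $D$, with an identification of $\fQ$ with the pullback of the universal deformation.

Suppose that this is done on one infinitesimal neighborhood of $Y$, with ideal $J$ in the next. Locally, the extensions of $c$ form a torsor under $T_D\otimes J$. This torsor maps equivariantly to the torsor of extensions of the aperture, and the map is bijective by (D1) and (D2). So there is a unique local extension inducing $\fQ$, and the local extensions glue.

By Proposition \ref{prop:leaves}, the differential of $c$ identifies the normal bundle $N$ of $Y$ with $T_D\otimes\cO_Y$. Thus the $c^*t_i$ form a regular sequence generating the ideal of $Y$, and $c$ is flat with closed fiber $Y$. We obtain a map from $D$ to the Hilbert scheme of $X_{\kb}$ whose differential $T_D\to H^0(Y,N)$ is bijective. As $D$ is formally smooth, it is the completion of the Hilbert scheme at $[Y]$. The completion of the universal family along $Y$ is then $\widehat X_Y$.

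\smallskip
\emph{Step 2: the leaves cover $X$.}
By Lemma \ref{lem:hasse}, an integral closed subscheme $Z$ of dimension $e$ satisfies $\omega\cdot H^{e-1}\cdot Z\geq0$, with equality exactly when $Z$ lies in one stratum. This intersection number is constant in flat families. Hence, if a connected subscheme of pure dimension $e$ lies in the same connected component of the Hilbert scheme as a leaf, then its support is a leaf.

Small deformations of a leaf are smooth and connected, so the leaves form an open subscheme $S$ of the Hilbert scheme. It is Galois stable, hence defined over $k$, and it is non-empty by Proposition \ref{prop:leaves}. By Step 1, $S$ is smooth of dimension $d$ and the universal family $\mathscr Y\to S$ is \'etale over $X$. Since leaves are disjoint, $\mathscr Y\to X$ is an open immersion.

Take the closure of a component of $S$ in the Hilbert scheme. The family over this closure is proper and dominates $X$, so it surjects onto $X$. Its members are flat limits of leaves, so they are connected of pure dimension $e$, and their supports are leaves. Thus every closed point of $X_{\kb}$ lies on a leaf, and $\mathscr Y\simeq X$. This defines $f$. As the image of $X$, the scheme $S$ is geometrically connected and closed in the Hilbert scheme, hence projective.

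\smallskip
\emph{Step 3: descent of the aperture.}
Let $\fQ_n$ be the $n$-truncation of $\fQ$. By (D3), the isomorphisms between its two pullbacks to $X\times_SX$ form an affine scheme $I_n$ of finite type over $X\times_SX$. Let $J_n$ be the $S$-scheme parametrizing those sections of $I_n$, over the fibers of $X\times_SX\to S$, which restrict to the identity on the diagonal. It exists and is locally of finite type because $X\times_SX$ is flat and projective over $S$.

Let $R$ be an Artinian local $\kb$-algebra with residue field $\kb$, and take an $R$-point of $S$. By Step 1, $\fQ|_{X_R}$ is pulled back from $R$. So $I_n$ is there the pullback of an affine group scheme over $R$. Since $H^0(X_R\times_RX_R,\cO)=R$, exactly one section is the identity on the diagonal. Thus $J_n(R)\to S(R)$ is bijective for all such $R$, and $J_n\to S$ is an isomorphism.

The resulting isomorphisms satisfy the cocycle condition and are compatible in $n$, as one checks over the same rings $R$. So $\fQ$ descends to $S$. Its Kodaira--Spencer map on $S$ is a surjection of bundles of rank $d$, hence bijective.

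\smallskip
\emph{Step 4: ampleness.}
The canonical bundle of $S$ is $\omega$. Let $Z\subseteq S_{\kb}$ be integral of dimension $r>0$. Then $f^{-1}(Z)$ has dimension greater than $e$, so $Z$ is not contained in one stratum. By Lemma \ref{lem:hasse}, a positive power of $\omega|_Z$ is represented by a non-empty effective Cartier divisor. Induction on $r$ gives $\omega^r\cdot Z>0$, and the Nakai--Moishezon criterion applies.
\end{proof}

\subsection{The structure theorem}\label{ss:structure}

We now drop the assumption of semisimplicity.

\begin{thm}\label{thm:structure}
Let $\fQ$ be a formally smooth aperture on a smooth projective $k$-variety $X$. Suppose that $\fQ$ is formally \'etale or rational, and let $\fQ_\cM$ be as in Proposition \ref{prop:levi}. After replacing $X$ by a finite \'etale cover, the following hold.
\begin{enumerate}
\item There is a smooth surjection $f\colon X\to S$ with connected fibers onto a smooth projective variety with ample canonical bundle, and $\fQ_\cM$ is the pullback of a formally \'etale aperture on $S$.
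\item If $\fQ$ is formally \'etale, then $X$ is a torsor under an abelian scheme over $S$.
\end{enumerate}
\end{thm}

\begin{proof}
Strata and leaves refer to $\fQ_\cM$. If $\fQ$ is formally \'etale, then by \eqref{eq:tangent} and Proposition \ref{prop:leaves} the tangent bundle of a leaf is $\gr^{-1}\bar E(\Lie\cU)$. Every representation of $\cP$ has a filtration whose graded pieces are representations of $\cM$. So this bundle is numerically flat by Proposition \ref{prop:stratum}(1). Thus Proposition \ref{prop:constant} applies to $\fQ_\cM$ in both cases, and (1) follows from Theorem \ref{thm:fibration}.

For (2), let $Y$ be a leaf. We first show that its Albanese morphism is finite. Suppose that it contracts a curve, with normalization $C$. Descend $Y$ and $C$ to a finite field over which $C$ has a rational point. Let $\Lambda_C\subseteq\Lambda_Y$ be the monodromy groups at this point of the isocrystal underlying the \emph{original} aperture $\fQ$. They are unipotent, since $\fQ_\cM$ is constant on $Y$, and Frobenius acts on them.

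There are compatible Frobenius-equivariant injections
\[
\Hom(\Lambda_Y,\mathbb G_a)\hookrightarrow H^1_{\mathrm{crys}}(Y)[1/p],\qquad
\Hom(\Lambda_C,\mathbb G_a)\hookrightarrow H^1_{\mathrm{crys}}(C)[1/p].
\]
So both abelianizations are pure of weight $-1$, and $\Lie[\Lambda_Y,\Lambda_Y]$ has weights at most $-2$. The first crystalline cohomology of $Y$ comes from its Albanese variety, and therefore restricts to zero on $C$. Hence $\Lambda_C\subseteq[\Lambda_Y,\Lambda_Y]$. Comparing weights, $\Lambda_C$ has trivial abelianization, so it is trivial.

The de Rham bundles of $\fQ$ on $C$ are iterated extensions of those of $\fQ_\cM$, so they are numerically flat. By Lemma \ref{lem:lattice} the $F$-crystal of $\fQ$ is constant on $C_{\kb}$, and $\KS$ vanishes on $T_C$. This is impossible, because $\KS$ is injective and $C\to X$ is generically unramified.

Thus the Albanese morphism of $Y$ is finite. The canonical bundle of $Y$ is numerically trivial, hence torsion as we are over $\kb$. By the main theorem of \cite{HPZ}, a smooth projective variety of Kodaira dimension $0$ with generically finite Albanese morphism is birational to an abelian variety. So the Albanese morphism of $Y$ is finite and birational, hence an isomorphism. Finally, a smooth projective family of abelian varieties over $S$ is an abelian scheme wherever it has a section \cite[Theorem 6.14]{GIT}, and so is a torsor under its Albanese scheme.
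\end{proof}

\section{Canonical lifts and comparison with Shimura varieties}\label{s:shimura}

In this section we identify the base of the fibration. Fix a smooth projective $k$-variety $S$ of positive dimension, with ample canonical bundle and a formally \'etale aperture $\fQ$. We again write $(\cG,\mu)$ for its group and type.

\subsection{The canonical lift and its uniformization}\label{ss:lift}

\begin{prop}[cf.\ \cite{Xia1} for curves]\label{prop:lift}
The pair $(S,\fQ)$ lifts to a smooth projective $W$-scheme $\sS$ with a formally \'etale aperture on its $p$-adic completion. The lift is unique up to unique isomorphism.
\end{prop}
\begin{proof}
An affine open subset of $S$ has a smooth formal lift, and by (D1) the aperture lifts to it. The Kodaira--Spencer map remains bijective, so the lifted aperture is formally \'etale. By formal \'etaleness, any two such lifts are uniquely isomorphic as lifts of the pair. They therefore glue to a smooth proper formal scheme. Its canonical bundle lifts an ample line bundle, so it is algebraizable by Grothendieck's existence theorem.
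\end{proof}

The next statement is a form of the uniformization theorems of \cite{KO} and \cite{Sim}. We give the argument because the domain may be reducible.

\begin{prop}\label{prop:unif}
The universal cover of $\sS(\C)$ is $\cD(\cG,\mu)$.
\end{prop}
\begin{proof}
The de Rham realization of the lifted aperture algebraizes to a filtered $\cG$-bundle with integrable connection on $\sS$. Let $\fg_j=\fg_j^{-1}\oplus\fg_j^0\oplus\fg_j^1$ be the simple factors of $\Lie\cG^{\mathrm{ad}}_\C$ on which $\mu$ is non-trivial. Taking graded pieces gives systems of Hodge bundles $V_j=V_j^{-1}\oplus V_j^0\oplus V_j^1$ on $\sS_\C$, with vanishing rational Chern classes. Their Higgs field is the adjoint action of $T_\sS\simeq\bigoplus_jV_j^{-1}$.

We show that each $V_j$ is stable for the canonical polarization. By the Aubin--Yau theorem, $T_\sS$ is polystable of some slope $-s<0$. The bundles $V_j^{-1}$, $V_j^0$ and $V_j^1$ are direct summands of $T_\sS$, $\End T_\sS$ and $\Omega^1_\sS$, so they are semistable of slopes $-s$, $0$ and $s$. Let $F\subseteq V_j$ be a saturated graded Higgs subsheaf. Then
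\[
\deg F\leq s\,(\rk F^1-\rk F^{-1}).
\]

At a general point, $F$ is a graded subspace $\mathfrak f\subseteq\fg_j$ stable under $\fg_j^{-1}$. Choose a compact real form compatible with the grading. Let $\pi$ be the orthogonal projection onto $\mathfrak f$, and let $x_a$ be the adjoint operators of an orthonormal basis of $\fg_j^{-1}$. By invariance, $\sum_a[x_a^*,x_a]$ is $c$ times the grading operator, with $c>0$. Since $x_a\pi=\pi x_a\pi$, we get
\[
c\,(\rk F^1-\rk F^{-1})=\sum_a\tr\big(\pi[x_a^*,x_a]\big)=-\sum_a\|\pi x_a(1-\pi)\|^2\leq0.
\]
If equality holds then $\mathfrak f$ is also stable under $\fg_j^1$, so it is an ideal. Hence $\deg F<0$ unless $F$ is $0$ or $V_j$.

By \cite[Theorem 1 and \S\S8--9]{Sim}, a principal system of Hodge bundles whose adjoint system is polystable with vanishing Chern classes comes from a polarized variation of Hodge structure. Here the period map goes from the universal cover to $\cD(\cG,\mu)$, and its differential is $\KS$. So it is a local isometry for the pulled-back metric. That metric is complete because $\sS(\C)$ is compact. The period map is therefore a covering, and hence an isomorphism.
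\end{proof}

Theorems \ref{i:etale} and \ref{i:smooth} follow from Theorem \ref{thm:structure} and Propositions \ref{prop:lift} and \ref{prop:unif}.

\subsection{Comparison of \'etale realizations}

Let $\mathbb L$ be the $G^\nc(\Q_p)$-local system on $\sS_K$ obtained from the \'etale realization of the lifted aperture. It is crystalline, and its filtered $F$-isocrystal is the one attached to the aperture \cite[Theorem 2.10]{IKY3}. For an adjoint Shimura datum $(\mathbf G,\mathbf X)$ and a neat level $\mathsf K$, let $\mathbb V$ be the canonical $\mathbf G(\Q_p)$-local system on $\Sh_{\mathsf K}(\mathbf G,\mathbf X)$. By \cite[Theorem 1.2]{DLLZ}, $\mathbb V$ is de Rham and its filtered connection is the automorphic one. Our use of superrigidity to compare local systems follows that paper.

\begin{thm}\label{thm:shimura}
Suppose that $\sS$ has higher rank. Then there are an adjoint Shimura datum $(\mathbf G,\mathbf X)$, a neat level $\mathsf K$, a projection $\pi\colon\mathbf G_{\Q_p}\to G^\nc$ onto a direct factor, a finite extension $K'/K$, and a $K'$-variety $T$ with finite \'etale maps
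\[
\sS_{K'}\longleftarrow T\longrightarrow\Sh_{\mathsf K}(\mathbf G,\mathbf X)_{K'},
\]
such that $\mathbb L|_T\simeq\pi_*\mathbb V|_T$.
\end{thm}

\begin{proof}
Write $\sS(\C)=\Gamma\backslash\cD$. By hypothesis, a subgroup $\Gamma'$ of finite index is a product of irreducible lattices in groups of real rank at least $2$. These are arithmetic by Margulis \cite[Chapter IX]{Mar}. So, after shrinking $\Gamma'$, there is an adjoint Shimura datum $(\mathbf G,\mathbf X)$ with $\cD$ a component of $\mathbf X$, such that $\Gamma'$ is an arithmetic subgroup of the simply connected cover $\mathbf G^{\mathrm{sc}}$ whose image lies in a neat level $\mathsf K$.

By superrigidity \cite[Chapter VIII, Theorem B]{Mar}, any representation of $\Gamma'$ over a field of characteristic $0$ agrees on a subgroup of finite index with an algebraic representation of $\mathbf G^{\mathrm{sc}}$. Shrinking again, the geometric monodromy of $\mathbb L$ is therefore given on $\Gamma'$ by a homomorphism $\pi\colon\mathbf G^{\mathrm{sc}}_{\Q_p}\to G^\nc$. The variety $T=\Gamma'\backslash\cD$ and its two maps descend to a finite extension $K'$ of $K$. By construction $\mathbb L$ and $\pi_*\mathbb V$ agree on $T_{\overline K}$.

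We show that $\pi$ is surjective. Liu--Zhu \cite[Theorem 2.1 and \S3]{LZ} construct a tensor functor from $p$-adic local systems on $T$ to Higgs bundles on $T_{\C_p}$. It depends only on the geometric local system, and it sends a de Rham local system to the graded object of its filtered connection. Evaluate the Higgs fields at a point. For $\mathbb V$ the tangent space is identified with the nilradical $\mathfrak n'\subseteq\Lie\mathbf G_{\C_p}$ of a parabolic whose flag variety is the compact dual of $\cD$. For $\mathbb L$ it is identified with such a nilradical $\mathfrak n\subseteq\Lie G^\nc_{\C_p}$. So, up to conjugation, $d\pi$ maps $\mathfrak n'$ isomorphically onto $\mathfrak n$.

Let $\mathfrak h'$ and $\mathfrak h$ be the ideals generated by $\mathfrak n'$ and $\mathfrak n$. Both have the dimension of the automorphism group of $\cD$. Each simple factor of $\mathfrak h'$ meets $\mathfrak n'$ non-trivially, so $d\pi$ is injective on $\mathfrak h'$. Also $d\pi(\mathfrak h')\subseteq\mathfrak h$, so equality holds. The image of $d\pi$ is defined over $\Q_p$, and the Galois conjugates of $\mathfrak h$ span $\Lie G^\nc$ by the definition of $G^\nc$. Hence $\pi$ is surjective. As $G^\nc$ is adjoint, $\pi$ factors through a projection of $\mathbf G_{\Q_p}$ onto a direct factor.

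The two homomorphisms $\pi_1(T)\to G^\nc(\Q_p)$ defined by $\mathbb L$ and $\pi_*\mathbb V$ agree on the normal subgroup $\pi_1(T_{\overline K})$. The image of this subgroup is Zariski dense by Borel's density theorem, so it has trivial centralizer. The two homomorphisms are therefore equal.
\end{proof}

\subsection{Application to geometric origin}

\begin{cor}\label{cor:origin}
Suppose that $\sS$ has higher rank and that all factors of $G^\nc$ have type $A$, $B$ or $C$. Then there are a smooth variety $U$, a dominant generically finite map $U\to S$, and an abelian scheme $A/U$ such that $\cE(\Lie G^\nc)|_U$ is a direct summand of $\End H^1_{\mathrm{crys}}(A/U)$.
\end{cor}
\begin{proof}
Each $\Q$-simple factor of $\mathbf G$ has the type of some factor of $\cD$. So $(\mathbf G,\mathbf X)$ is the adjoint of a datum of Hodge type \cite[2.3.10]{Del79}. After replacing $T$ by a finite \'etale cover, we obtain an abelian scheme $A/T$ such that the adjoint local system $\ad\mathbb V$ is a direct summand of $\End V_pA$. By Theorem \ref{thm:shimura}, so is $\ad\mathbb L$.

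Since $\Gamma$ is cocompact, $\mathbf G$ is anisotropic over $\Q$. By Morita's conjecture, proved in \cite{Lee}, the abelian varieties at the $\overline\Q$-points of this Hodge-type Shimura variety have potentially good reduction everywhere. Hence the closure of its image in a Siegel moduli scheme $\mathscr A$ over $\cO_{K'}$, with auxiliary level prime to $p$, is proper.

Let $\mathscr T$ be the normalization in $T$ of the closure of the image of $T$ in $\sS\times\mathscr A$. It is proper over $\cO_{K'}$ and $A$ extends over it. In particular, some component of its special fiber dominates $S$. After enlarging $K'$, we may assume by \cite{Epp} that $\mathscr T$ is smooth over $\cO_{K'}$ along a dense open subset $U$ of such a component. On the generic fiber of the formal completion along $U$, both $\ad\mathbb L$ and $\End V_pA$ are crystalline \cite{Fal}. Passing to the associated $F$-isocrystals gives the result.
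\end{proof}

Theorem \ref{i:shimura} follows from Theorem \ref{thm:shimura}, and from Corollary \ref{cor:origin} by pullback along $X\to S$.

\end{document}
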